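\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, theorem, latexsym}
\numberwithin{equation}{section}

\theoremstyle{plain}
\theorembodyfont{\itshape}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theorembodyfont{\rmfamily}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newenvironment{proof}{{\noindent \textbf{Proof}\,\,}}{\hspace*{\fill}$\Box$\medskip}

\def\zz{\mathbb Z}
\def\rr{\mathbb R}
\def\TT{\mathbb T}
\def\EE{\mathbb E}
\def\La{\Lambda}
\def\la{\lambda}
\def\wt{\widetilde}
\def\sign{\operatorname{sign}}
\def\mes{\operatorname{mes}}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}
\def\Hess{\operatorname{Hess}}
\def\ind{\operatorname{ind}}

\title{On absence of phase-lock areas in a model of Josephson junction driven by three frequencies}
\author{Claude}
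\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An overdamped Josephson junction driven by a sinusoidal current has phase-lock areas. At low frequency they fill a large domain of the parameter plane, up to exponentially thin gaps. We add two or more weak tones with Diophantine frequency ratios. We prove that, once the frequency is low enough, no phase-lock area remains in this domain away from explicit analytic curves. The mean voltage grows at least linearly with the constant bias on every interval, however short, and the equation has a strange nonchaotic attractor for every parameter value. Both properties persist under small analytic perturbations of the drive. The proof uses a new invariant of multi-frequency $SL_2(\rr)$-cocycles, built from the curvature of the curves where the number of phase slips jumps. The same invariant applies to two-frequency Schr\"odinger operators with an arbitrary analytic Morse potential at large coupling. It bounds their density of states from below, and so excludes spectral gaps, away from finitely many rescaled energies.
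\end{abstract}

\section{Introduction}

We study the question of when the Shapiro steps of an overdamped Josephson junction disappear. Under a sinusoidal drive each step vanishes only at isolated values of the amplitude. We show that under a drive with three frequencies all the steps can be absent throughout open sets of parameters.

\subsection{Main result}

The overdamped junction is modeled by the equation
\begin{equation}\frac{d\phi}{dt}=-\sin\phi+B+A\cos\omega t,\qquad A,\omega>0.\label{jos}\end{equation}
Its {\it mean voltage} is $V=\lim_{t\to\infty}\phi(t)/t$, that is, $\omega$ times the rotation number. The {\it phase-lock areas} are the level sets of $V$ in the $(B,A)$-plane that have interior points. Their horizontal sections are the {\it Shapiro steps.}

The areas occur only for $V\in\omega\zz$ \cite{bkt}. The points with $A>0$ where a step shrinks to zero length are called adjacencies. V.M.Buchstaber and A.A.Glutsyuk \cite{bg} described them by an explicit analytic equation, and Yu.Bibilo and Glutsyuk \cite{bibgl} proved that those of one area lie on one vertical line. As $\omega\to0$, the areas fill the domain
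$$\mathcal D=\{(B,A) \ : \ A>\big||B|-1\big|\}$$
up to exponentially thin gaps \cite{krs}; see also \cite{g26}.

We ask what remains of this picture when the drive is not exactly monochromatic:
\begin{equation}\frac{d\phi}{dt}=-\sin\phi+B+A\cos\omega t+\delta\sum_{i=1}^m a_i\cos(x_i+\alpha_i\omega t).\label{tones}\end{equation}
Throughout the paper $m\geq2$, and $\alpha\in\rr^m$ is a fixed {\it Diophantine} vector: for some $c,C>0$ one has $\operatorname{dist}(\langle n,\alpha\rangle,\zz)\geq c|n|^{-C}$ for all $n\in\zz^m\setminus\{0\}$. Almost every vector is Diophantine. We set $\TT=\rr/2\pi\zz$. Integrals over tori are taken with respect to the Haar probability measure.

Fix a complex strip around $\TT\times\TT^m$. Let $\mathcal O$ be the Banach space of bounded holomorphic functions on it that are real on the torus. Equation (\ref{tones}) is a particular case of
\begin{equation}\frac{d\phi}{dt}=-\sin\phi+F_x(\omega t),\qquad F_x(\tau)=F(\tau,x+\alpha\tau),\quad F\in\mathcal O.\label{gen}\end{equation}
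The mean voltage $V_\omega(F)$ exists and depends neither on $x$ nor on the solution \cite{herman, jm}. In the variables $\tau=\omega t$, $\theta=\phi+\frac\pi2$, equation (\ref{gen}) becomes $\omega\theta'=\cos\theta+F_x(\tau)$. This is the equation on the direction $e_\theta=(\cos\frac\theta2,\sin\frac\theta2)$ of a solution of the linear system
\begin{equation}\omega Y'=\frac12\left(\begin{matrix}0&1-F_x(\tau)\\1+F_x(\tau)&0\end{matrix}\right)Y.\label{lin}\end{equation}

Let $\gamma_\omega(F)$ be twice the upper Lyapunov exponent of (\ref{lin}), measured in the time $t$. Suppose that it is positive. By the Oseledets theorem, (\ref{gen}) then has two invariant graphs of measurable functions $\TT^{m+1}\to\TT$, a repeller and an attractor. For almost every $x$, each solution outside the repeller approaches the attractor at the exponential rate $\gamma_\omega(F)$. We call the attractor {\it strange nonchaotic}, cf.\ \cite{gopy}, if there is no nonempty open set on which it coincides almost everywhere with a continuous function.

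\begin{theorem}\label{main} Let $a_1a_2\neq0$. There is an explicit analytic function on $\mathcal D$, vanishing on no horizontal segment, whose zero set $\mathcal E$ has the following property. For every compact set $K\subset\mathcal D\setminus\mathcal E$ and every small enough $\delta>0$ there exist $c,\omega_0>0$ such that for $0<\omega<\omega_0$ equation (\ref{tones}) satisfies the following statements.

1) On every horizontal segment contained in $K$ one has
$$V(B',A)-V(B,A)\geq c\,(B'-B),\qquad B'>B.$$
In particular, $K$ contains no Shapiro step, nor a subinterval of one.

2) For every $(B,A)\in K$ there is a strange nonchaotic attractor.
\end{theorem}

\begin{remark} The set $\mathcal E$ is defined by (\ref{exc}). It contains the axis $B=0$. The theorem says nothing about $\mathcal E$, nor about the domain $|B|>A+1$. In the remaining domain $|B|+A<1$ the zero step survives for small $\delta$, since solutions cannot leave the segment $|\phi|\leq\frac\pi2$.
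\end{remark}

Theorem \ref{main} will be deduced from a theorem on general drives, which involves no small amplitude.

\begin{definition}\label{trans} A drive $F\in\mathcal O$ is {\it transversal} if there exist numbers $\tau_0<\dots<\tau_k=\tau_0+2\pi$ such that for all $x$ and $j$ one has $|F_x(\tau_j)|<1$, and the function $F_x^2-1$ has exactly two zeros in $(\tau_{j-1},\tau_j)$, both simple. Its {\it actions} are the integrals between these zeros:
$$S_j(x)=\int\sign(F_x)\sqrt{F_x^2-1}\,d\tau,\qquad j=1,\dots,k.$$
\end{definition}

Transversality is an open condition. The actions can be written as contour integrals, so they depend analytically on $x$ and $F$.

Let $S$ be a real-analytic function on $\TT^m$. Freeze $x_3,\dots,x_m$, and let $e=e(x)$ be a unit tangent vector to the level curve of $S$ in the $(x_1,x_2)$-torus. Set
$$\mathcal K(S)=-\int_{\TT^m}\Hess S(e,e)\,dx,$$
and $\mathcal K(S)=0$ if $S$ does not depend on $(x_1,x_2)$. If the restrictions of $S$ to these two-tori are Morse functions, then the coarea and Gauss--Bonnet formulas express $\mathcal K(S)$ through their critical points $P$:
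\begin{equation}\mathcal K(S)=\frac1{2\pi}\int\sum_P(-1)^{\ind P}S(P)\,dx_3\dots dx_m.\label{euler}\end{equation}

\begin{theorem}\label{general} Let $F^0$ be a transversal drive whose actions are non-constant and satisfy $\sum_j\mathcal K(S_j)\neq0$. Then there exist an open ball $\mathcal U\subset\mathcal O$ centered at $F^0$ and $c,\omega_0>0$ such that the following holds for $0<\omega<\omega_0$.

1) One has $V_\omega(F+b)-V_\omega(F)\geq cb$ whenever $b>0$ and $F,F+b\in\mathcal U$.

2) For every $F\in\mathcal U$ equation (\ref{gen}) has a strange nonchaotic attractor.

\noindent Moreover, $\gamma_\omega(F)\to\int_{\TT^{m+1}}\sqrt{\max(1-F^2,0)}$ as $\omega\to0$, uniformly on $\mathcal U$.
\end{theorem}

\begin{remark} Strange nonchaotic attractors were observed numerically in quasi-periodically forced pendulum and Josephson equations in \cite{boa, rboag}. With two frequencies they appear there on a Cantor set of parameters, between the phase-lock areas. Existence theorems for other systems, on parameter sets of positive measure, are proved in \cite{young, bjerklov, jaeger}. For maps not homotopic to the identity such attractors persist for a topological reason \cite{herman, huntott}. No such reason is available for (\ref{gen}), whose flow maps are homotopic to the identity. We know of no earlier explicit differential equation for which these attractors were proved to exist on an open set of drives.
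\end{remark}

Shapiro steps are analogous to spectral gaps, and the method also applies to the operators
\begin{equation}(\mathcal Lu)_n=-u_{n+1}-u_{n-1}+\la v(x+2\pi n\alpha)u_n,\qquad u\in l_2(\zz).\label{schr}\end{equation}
Let $\mathcal N_\la$ denote the integrated density of states of $\mathcal L$.

\begin{theorem}\label{thschr} For every real-analytic Morse function $v$ on $\TT^2$ there exists a finite set $\mathcal E_v\subset\rr$ with the following property. For every Diophantine $\alpha$ and every segment $J\subset[\min v,\max v]\setminus\mathcal E_v$ there exist $c,\la_0>0$ such that
$$\mathcal N_\la(\la E')-\mathcal N_\la(\la E)\geq c\,(E'-E)\quad\text{for all }\la>\la_0\text{ and }E<E'\text{ in }J.$$
In particular, the spectrum of $\mathcal L$ contains $\la J$.
\end{theorem}

\begin{remark} With one typical frequency and an analytic potential, the spectrum of (\ref{schr}) at large coupling is a Cantor set \cite{gs11}. It is also a Cantor set for a generic continuous potential and any number of frequencies \cite{abd}. V.Chulaevsky and Ya.Sinai \cite{cs} argued that for a generic smooth potential with two frequencies it is a segment. M.Goldstein, W.Schlag and M.Voda \cite{gsv} proved this at large coupling for analytic Morse potentials that satisfy further conditions, including quantitative transversality of $v$ to its shifts. Their theorem covers the whole spectrum, and ours does not. Theorem \ref{thschr} needs no condition on the shifts, and it gives a lower bound for the density of states.
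\end{remark}

The idea of the proofs is the following. The number of turns made by $\theta$ in $N$ periods is an integer-valued function of the phases $x$, which jumps across some curves. We integrate over these curves a bounded function of their slope and curvature, with the sign of the jump. The resulting functional is additive and translation invariant. It is also small on functions with small support and moderate algebraic complexity, because the two sides of a thin domain almost cancel. By the Pl\"ucker relation, a second difference in $N$ of the number of turns has very small support. Hence the value of the functional is almost linear in $N$, and its slope can be computed from one period by the WKB method. If the slope is nonzero, the total length of the curves grows at least linearly in $N$. The phase is then sensitive to $x$, and therefore to $B$. This argument requires no elimination of resonances.

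The functional is modeled on the Hadwiger--Glur invariants of polygons \cite{hg}, which S.Grepstad and N.Lev \cite{gl} applied to sets of bounded discrepancy. The control of the Lyapunov exponent along the way is a variant of the avalanche principle of Goldstein and Schlag \cite{gs01}.

Section 2 carries out this plan for abstract cocycles. Section 3 contains the applications and proves the three theorems above.

\section{A curvature invariant of quasi-periodic cocycles}

\subsection{A functional on step functions}

\begin{definition} A {\it step function of complexity at most $D$}, $D\geq1$, is a function $n:\TT^m\to\zz\cap[-D,D]$ that is locally constant outside the zero set of a nonzero real trigonometric polynomial of degree at most $D$ in each variable.
\end{definition}

The complexity of a sum is at most the sum of the complexities. Fix a function $\psi:\rr^2\to[-1,1]$ with Lipschitz constant at most one. Write $\hat x=(x_1,x_3,\dots,x_m)$. For almost every $\hat x$ the function $x_2\mapsto n(x)$ has finitely many jumps. Near each of them the discontinuity set in the $(x_1,x_2)$-torus is the graph $x_2=g(x_1)$ of an analytic function. Let $[n]$ denote the jump in the direction of increasing $x_2$. Set
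\begin{equation}H(n)=\int_{\TT^{m-1}}\ \sum_{\text{jumps}}[n]\,\psi\big(g'(x_1),g''(x_1)\big)\,d\hat x.\label{defH}\end{equation}
The functional $H$ is invariant under translations of $\TT^m$. It is additive, as one sees by using the product of the two polynomials for both summands.

\begin{lemma}\label{thin} Let $n$ be a step function of complexity at most $D$, and let $\mu=\mes\{n\neq0\}$. Then $|H(n)|\leq CD^7\mu^{1/8}$ with an absolute constant $C$.
\end{lemma}

\begin{proof} By the Fubini theorem and concavity of $\mu^{1/8}$, we may assume that $m=2$. In the coordinates $t_i=\tan\frac{x_i}2$, $|x_i|<\pi$, the discontinuities lie in the zero set of a square-free polynomial $P(t_1,t_2)$ of degree $O(D)$. Delete the values of $x_1$ at which the leading coefficient or the discriminant of $P$ in $t_2$ vanishes. There remain $O(D^2)$ intervals. Over each of them the zero set consists of $O(D)$ disjoint analytic graphs, on which $\partial P/\partial t_2\neq0$.

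Add the graphs $x_2=\pm\pi$. We obtain $O(D^3)$ cells $\{x_1\in I,\ g_-<x_2<g_+\}$, on each of which $n$ is constant. The number $H(n)$ is the sum over the cells of
\begin{equation}\frac n{2\pi}\int_I\big(\psi(g_-',g_-'')-\psi(g_+',g_+'')\big)\,dx_1.\label{cell}\end{equation}

Consider a cell with $n\neq0$ and its width $\Delta=g_+-g_->0$. Each of the functions $\Delta'$, $\Delta''$ either vanishes identically or has $O(D^3)$ zeros. Indeed, by implicit differentiation, its isolated zeros give isolated points of a set in $\rr^3$ defined by $P(t_1,t_2^-)=P(t_1,t_2^+)=0$ and one more polynomial equation of degree $O(D)$. Such a set has $O(D^3)$ connected components \cite{milnor}. Thus $\Delta$ and $\Delta'$ have $O(D^3)$ intervals of monotonicity.

For a monotone function $f$, the set $\{|f|\leq\eta,\ |f'|>\sqrt\eta\}$ has length at most $2\sqrt\eta$. Since $\int_I\Delta\leq4\pi^2\mu$, one has $\Delta\leq\mu^{1/2}$ outside a set of length $O(\mu^{1/2})$. Apply the above observation to $\Delta$ and then to $\Delta'$. It gives $|\Delta'|\leq\mu^{1/4}$ and $|\Delta''|\leq\mu^{1/8}$ outside a set of length $O(D^3\mu^{1/8})$. The function $\psi$ is bounded and Lipschitz, so (\ref{cell}) is $O(D^4\mu^{1/8})$. Summation over the cells proves the lemma.
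\end{proof}

\subsection{Passage from one period to infinite time}

Set $Tx=x+2\pi\alpha$. We use the following large deviation theorem; see \cite[section 9]{gs01}, and also \cite[chapter 5]{bourgain}, \cite[chapter 6]{dk}.

\begin{theorem}\label{ldt} For every complex strip around $\TT^m$ there exist $\sigma,N_0>0$, depending only on the strip and $\alpha$, with the following property. Let $N\geq N_0$. Let $u$ be plurisubharmonic on the strip, $|u|\leq1$, and let $|u(Tx)-u(x)|\leq1/N$ on $\TT^m$. Then
$$\mes\Big\{x\in\TT^m : \Big|u(x)-\int u\Big|>N^{-\sigma}\Big\}\leq\exp(-N^\sigma).$$
\end{theorem}

Fix $k\geq1$ and constants $0<c_0<1<C_0$. Let $\La$ be a large parameter. Consider maps $M_1,\dots,M_k:\TT^m\to SL_2(\rr)$ together with lifts $h_{j,x}:\rr\to\rr$ of their projective actions, continuous in $x\in\TT^m$. Thus $h_{j,x}$ is increasing, commutes with the shift by $2\pi$, and $M_j(x)e_\theta$ is proportional to $e_{h_{j,x}(\theta)}$. We impose two conditions.

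\smallskip

(i) Each $M_j$ is holomorphic in the strip $|\im x|<c_0$, and $\|M_j\|\leq e^{C_0\La}$ there. On $\TT^m$ one has $|h_{j,x}(0)|\leq C_0\La$.

\smallskip

(ii) There exist step functions $\nu_j$ of complexity at most $\La^{C_0}$ and continuous functions $\Theta_j:\TT^m\to[c_0,C_0]$ such that, outside a set of $x$ of measure at most $\exp(-\La^{c_0})$,
$$h_{j,x}([0,\pi])\subset(0,\pi)+2\pi\nu_j(x),$$
and each entry $y$ of $M_j(x)$ satisfies $\big|\log|y|-\La\Theta_j(x)\big|\leq\La^{1-c_0}$.

\smallskip

\noindent The inclusion in (ii) implies that $M_j(x)$ is, up to sign, a matrix with positive entries. Set
$$M=M_k\cdots M_1,\qquad M^N(x)=M(T^{N-1}x)\cdots M(x),$$
$$\nu=\sum_j\nu_j,\qquad\overline\Theta=\sum_j\int\Theta_j,$$
and let $h_x^N$ be the composition of the lifts that corresponds to $M^N(x)$. Choose $x\in\TT^m$, $\theta\in[0,\pi]$ and $\theta'\in[-\pi,0]$ at random, independently and uniformly. We denote the expectation by $\EE$ and write $\partial_2=\partial/\partial x_2$.

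\begin{theorem}\label{key} Under conditions (i) and (ii) one has, as $\La\to\infty$,
\begin{equation}\lim_{N\to\infty}\frac1N\,\EE\log\|M^N\|=\La\big(\overline\Theta+o(1)\big),\label{lyap}\end{equation}
\begin{equation}\liminf_{N\to\infty}\frac1N\,\EE\,\big|\partial_2h_x^N(\theta)\big|\geq\frac12|H(\nu)|-o(1).\label{sens}\end{equation}
The bounds on the terms $o(1)$ depend only on $\La$, $\alpha$, $k$, $c_0$, $C_0$.
\end{theorem}

For the proof we introduce
$$d_N=\det\big(M^N(x)e_\theta,\,e_{\theta'}\big),\qquad n_N=\Big\lfloor\frac{h_x^N(\theta)-\theta'}{2\pi}\Big\rfloor,\qquad\ell_N=\EE\log|d_N|.$$
For fixed $x$, each of the following events has probability $O(\sqrt\eta)$: the vector $M^Ne_\theta$ is shorter than $\sqrt\eta\,\|M^N\|$; the sine of its angle with $e_{\theta'}$ has modulus less than $\sqrt\eta$. Therefore
\begin{equation}\operatorname{Prob}\big(|d_N|<\eta\|M^N\|\big)=O(\sqrt\eta).\label{small}\end{equation}
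It follows that
\begin{equation}\ell_N=\EE\log\|M^N\|+O(1),\qquad\EE\log^2|d_N|=O(\La^2N^2).\label{moments}\end{equation}

The discontinuities of $n_N$ need not be algebraic, so we approximate it. Truncate the Fourier series of $M^N$ at degree $C_1\La N$. By (i), for a large enough constant $C_1$ the truncation $\wt M^N$ has the following property: the vector $\wt M^N(x)e_\theta$ is nonzero, and its direction is given by a function $\wt h_x^N(\theta)$ that is $e^{-\La N}$-close to $h_x^N(\theta)$ together with the first derivatives in $x$. Define $\wt n_N$ like $n_N$, with $\wt h$ in place of $h$. Then
\begin{equation}\operatorname{Prob}(\wt n_N\neq n_N)\leq e^{-\La N}.\label{approx}\end{equation}
For almost all $(\theta,\theta')$ the function $x\mapsto\wt n_N$ is a step function of complexity $O(\La N)$, with the polynomial $\det(\wt M^N(x)e_\theta,e_{\theta'})$. Set
$$H_N=\EE\,H(\wt n_N).$$
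By concavity, Lemma \ref{thin} applies to such averages too, with $\mu$ being the probability that the function is nonzero.

\begin{proposition}\label{start} For $1\leq N\leq\lceil\La\rceil$ one has
$$\ell_N-\ell_{N-1}=\La\big(\overline\Theta+o(1)\big),\qquad H_N=NH(\nu)+o(1).$$
\end{proposition}

\begin{proof} Outside a set of $x$ of measure $O(\La\exp(-\La^{c_0}))$, condition (ii) holds for all the factors of $M^N(x)$. Up to sign they are then positive matrices. Multiplication of a nonnegative matrix by a matrix with entries in $[y_1,y_2]$, $y_1>0$, multiplies the sum of its entries by a number in $[2y_1,2y_2]$. Hence for these $x$
$$\log\|M^N\|-\log\|M^{N-1}\|=\La\sum_j\Theta_j(T^{N-1}x)+O(\La^{1-c_0}).$$
The left-hand side is $O(\La)$ for all $x$. Together with (\ref{moments}) this gives the first formula.

For the same $x$, the inclusion in (ii) gives $n_N=\sum_{i=0}^{N-1}\nu(T^ix)$. So the difference $\wt n_N-\sum_i\nu\circ T^i$ is nonzero with probability $O(\La\exp(-\La^{c_0}))$. Its complexity is bounded by a power of $\La$. The second formula follows from Lemma \ref{thin}, additivity and translation invariance.
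\end{proof}

\begin{proposition}\label{second} Let $\La$ be large enough, $N\geq\La$ and $\ell_N\geq c_0\La N/2$. Then
$$|\ell_{N+1}-2\ell_N+\ell_{N-1}|\leq N^{-2},\qquad|H_{N+1}-2H_N+H_{N-1}|\leq N^{-2}.$$
\end{proposition}

\begin{proof} Take four independent uniformly distributed angles $\theta_0,\theta_1\in[0,\pi]$ and $\theta_N,\theta_{N+1}\in[-\pi,0]$. Regard $\theta_i$ as an initial condition at the time $i$. Transport the vector $e_{\theta_i}$ and the angle $\theta_i$ to the time $N$, by the matrices and by their lifts respectively. Denote the results by $Y_i$ and $\vartheta_i$. For $i\in\{0,1\}$ and $j\in\{N,N+1\}$ set
$$d_{ij}=\det(Y_i,Y_j),\qquad n_{ij}=\Big\lfloor\frac{\vartheta_i-\vartheta_j}{2\pi}\Big\rfloor.$$
Both expressions are unchanged by transport to another time. Hence they are the values of $d_{j-i}$ and $n_{j-i}$ at $(T^ix,\theta_i,\theta_j)$. The Pl\"ucker relation and (i) give
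\begin{equation}|d_{0,N}d_{1,N+1}-d_{0,N+1}d_{1,N}|=|\det(Y_0,Y_1)\det(Y_N,Y_{N+1})|\leq e^{2kC_0\La}.\label{pluck}\end{equation}

The function $u=(2kC_0\La N)^{-1}\log\|M^N\|$ satisfies the assumptions of Theorem \ref{ldt}. That theorem, (\ref{small}), (\ref{moments}) and the lower bound on $\ell_N$ show that
$$|d_{0,N}|,\ |d_{1,N+1}|\geq e^{c_0\La N/4}$$
outside an event of probability $\mu_N=O(\exp(-N^\sigma)+e^{-N})$. Outside this event (\ref{pluck}) yields
$$X:=\frac{d_{0,N+1}\,d_{1,N}}{d_{0,N}\,d_{1,N+1}}=1+O(e^{-N}).$$
One has $\ell_{N+1}-2\ell_N+\ell_{N-1}=\EE\log|X|$. By (\ref{moments}) and the Cauchy--Schwarz inequality, the exceptional event contributes $O(\La N\sqrt{\mu_N})$ to this expectation. Since $\La\leq N$, the first inequality follows.

Now consider the integer
$$\xi=n_{0,N+1}+n_{1,N}-n_{0,N}-n_{1,N+1}.$$
The same combination of the differences $\vartheta_i-\vartheta_j$ vanishes, so $|\xi|\leq1$. The cross-ratio $X$ does not change if each $d_{ij}$ is replaced by $\sin\frac12(\vartheta_i-\vartheta_j)$, and the sign of this sine is $(-1)^{n_{ij}}$. Thus $\xi$ is even, and hence zero, whenever $X>0$.

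Form the same combination of the functions $\wt n$. It has complexity $O(\La N)$. By (\ref{approx}), it is nonzero with probability at most $\mu_N+4e^{-\La(N-1)}$. By additivity and translation invariance, the expected value of $H$ on it is $H_{N+1}-2H_N+H_{N-1}$. Lemma \ref{thin} gives the second inequality.
\end{proof}

\begin{proof} {\bf of Theorem \ref{key}.} One has $\overline\Theta\geq c_0$. By Proposition \ref{start}, the assumption of Proposition \ref{second} holds for $N=\lceil\La\rceil$. As long as it holds, the increments $\ell_{N+1}-\ell_N$ and $H_{N+1}-H_N$ change in total by at most $\sum_{N\geq\La}N^{-2}=o(1)$. In particular, the increments of $\ell_N$ remain greater than $c_0\La/2$. By induction the assumption holds for all $N\geq\La$. This proves (\ref{lyap}) and shows that
$$H_N/N=H(\nu)+o(1)\quad\text{uniformly in }N\geq\La.$$

The function $x_2\mapsto\wt n_N$ jumps only where $\wt h_x^N(\theta)\equiv\theta'\pmod{2\pi}$, and by at most one. The average over $\theta'$ of the number of such points is at most $\frac1\pi$ times the total variation of $\wt h_x^N(\theta)$ in $x_2$. Since $|\psi|\leq1$, we get
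$$|H_N|\leq2\,\EE\,|\partial_2\wt h_x^N(\theta)|\leq2\,\EE\,|\partial_2h_x^N(\theta)|+2.$$
This implies (\ref{sens}).
\end{proof}

\section{Applications to Josephson effect and Schr\"odinger operators}

In Subsection 3.1 we check conditions (i) and (ii) for a transversal drive. In Subsection 3.2 we compute $H(\nu)$ and prove Theorem \ref{general}. Theorems \ref{main} and \ref{thschr} are proved in Subsections 3.3 and 3.4.

\subsection{Transfer matrices of a transversal drive}

Let $F^0$ be a transversal drive with non-constant actions. Let $F$ lie in a small ball centered at $F^0$; all the estimates of this subsection are uniform on this ball. Set $\La=1/\omega$. Let $M_j(x)$ be the transfer matrix of system (\ref{lin}) from $\tau_{j-1}$ to $\tau_j$, and let $h_{j,x}$ be the corresponding flow map of the equation $\omega\theta'=\cos\theta+F_x$. Since $F_x(\tau+2\pi)=F_{Tx}(\tau)$, the maps $M^N(x)$ and $h_x^N$ describe $N$ periods. Condition (i) follows from the Gronwall inequality. Set
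$$\Theta_j(x)=\frac12\int_{\tau_{j-1}}^{\tau_j}\sqrt{\max(1-F_x^2,0)}\,d\tau.$$

The next lemma is a form of the Bohr--Sommerfeld rule. We need an error term that is analytic in $x$, so we include a proof by the classical complex WKB method; see, e.g., \cite{fedoryuk}.

\begin{lemma}\label{wkb} There exists a real-analytic function $S_j^\omega$ on $\TT^m$ such that $S_j^\omega=S_j+O(\omega^2)$ in a fixed complex strip and the following holds on $\TT^m$.

1) Each entry of $M_j(x)$ has the form
$$r\,e^{\La\Theta_j(x)}\cos\Big(\tfrac12\La S_j^\omega(x)+O(e^{-c\La})\Big),\qquad c\leq r\leq1/c,$$
where $c>0$ is a constant.

2) The difference $\big\lfloor\frac{h_{j,x}(0)+\pi}{2\pi}\big\rfloor-\big\lfloor\frac{\La S_j^\omega(x)+\pi}{2\pi}\big\rfloor$ does not depend on $x$.
\end{lemma}

\begin{proof} We omit the index $j$ and write $\tau_-=\tau_{j-1}$, $\tau_+=\tau_j$, $\varepsilon=\sign S$. Let $t_1<t_2$ be the two zeros of $F_x^2-1$, and let $\tau_*$ be their midpoint. On a thin upper half-neighborhood $\Omega$ of $[\tau_-,\tau_+]$, with $t_1$ and $t_2$ deleted, define
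$$p=\frac12(1-F_x^2)^{1/2},\qquad q=\Big(\frac{1-F_x}{1+F_x}\Big)^{1/4},\qquad\zeta(\tau)=\int_{\tau_*}^\tau p\,d\tau,$$
where $p$ and $q$ are positive at $\tau_-$. On the three real intervals of $\Omega$, from left to right, the argument of $p$ equals $0,-\frac\pi2,-\pi$, and the argument of $q$ equals $0,-\varepsilon\frac\pi4,-\varepsilon\frac\pi2$.

Thus $\zeta$ maps $[t_1,t_2]$ onto a vertical segment. It maps the two other intervals onto horizontal segments going to the left from the ends of the vertical one. The image of $\Omega$ is adjacent to this broken line from the outside. Hence, for a fixed small $\eta>0$, the point $\tau_*+i\eta$ can be joined to each of $\tau_-$, $\tau_*$, $\tau_+$ by a path in $\Omega$ along which $\re\zeta$ has strictly negative derivative.

The matrix in (\ref{lin}) has eigenvalues $\pm p$ and eigenvectors $w_\pm=(q,\pm q^{-1})$. The substitution $Y=e^{-\La\zeta}(u_-w_-+u_+w_+)$ turns (\ref{lin}) into
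$$u_-'=-\frac{q'}q\,u_+,\qquad u_+'=2\La p\,u_+-\frac{q'}q\,u_-.$$
Let $Z=(Z_1,Z_2)$ be the solution with $u_-=1$, $u_+=0$ at $\tau_*+i\eta$. Along our paths the second equation gives $|u_+|\leq C\omega\sup|u_-|$. The first one then gives $u_-=1+O(\omega)$. So at $\tau_-$, $\tau_*$, $\tau_+$ we have
\begin{equation}Z=e^{-\La\zeta}\big(qR_1,\,-q^{-1}R_2\big),\qquad R_1,R_2=1+O(\omega).\label{asymp}\end{equation}
The condition on the paths is open. Therefore the functions $R_{1,2}(\tau_\pm)$ extend holomorphically, with the same bound, to $x$ in a fixed strip. They also extend to the drives $F+b$ with small complex $b$. Set
$$S^\omega=S+2\varepsilon\omega\arg\frac{R_1(\tau_+)}{R_2(\tau_-)}.$$
This function of real $(x,b)$ extends holomorphically as well, and $S^\omega-S=O(\omega^2)$.

Let now $x$ and $\tau$ be real. Then $\overline Z$ is also a solution. The quantity $\varpi=\im(Z_1\overline{Z_2})$ does not depend on $\tau$, and (\ref{asymp}) at $\tau_*$ gives $\varpi=\varepsilon+O(\omega)$. In terms of the basis $Z,\overline Z$, the $s$-th row of the transfer matrix is
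\begin{equation}\varpi^{-1}\Big(\im\big(Z_s(\tau_+)\overline{Z_2(\tau_-)}\big),\ -\im\big(Z_s(\tau_+)\overline{Z_1(\tau_-)}\big)\Big).\label{row}\end{equation}
By (\ref{asymp}),
$$Z_1(\tau_+)\overline{Z_2(\tau_-)}=i\varepsilon r\exp\big(\La\Theta+\tfrac i2\varepsilon\La S^\omega\big),$$
where $r$ lies between two positive constants. This proves statement 1) for the upper left entry, even without the error term.

At $\tau_\pm$ the product $|Z_1Z_2|$ is exponentially large, while $\varpi$ is bounded. Hence the argument of $Z_1/Z_2=-q^2(1+O(\omega))$ is exponentially close to $0$ at $\tau_+$ and to $\pi$ at $\tau_-$. Together with (\ref{row}), this proves statement 1) for the other entries.

For statement 2), consider $h_x(0)+\pi$ and $\La S^\omega(x)+\pi$ for the drives $F+b$, as functions of $(x,b)$. Each of them belongs to $2\pi\zz$ exactly where the upper left entry vanishes. Both have positive derivative in $b$. For the first function this follows from the variational equation. For the second one it follows from $\partial_bS=\int|F_x|(F_x^2-1)^{-1/2}d\tau>0$. So the two integer parts jump on the same hypersurfaces and in the same way, and their difference is constant.
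\end{proof}

Let $\wt S_j$ be the truncation of the Fourier series of $S_j^\omega$ at degree $\sqrt\La$. It differs from $S_j^\omega$ by $O(e^{-c\sqrt\La})$ in the $C^2$-norm. Set
\begin{equation}\nu_j(x)=\Big\lfloor\frac{\La\wt S_j(x)+\pi}{2\pi}\Big\rfloor+\operatorname{const},\label{nuj}\end{equation}
with the constant from statement 2) of the lemma; this constant is $O(\La)$.

\begin{proposition}\label{condii} For small $\omega$ the functions $\nu_j$ and $\Theta_j$ satisfy condition (ii).
\end{proposition}

\begin{proof} The function $\nu_j$ jumps on $O(\La)$ level sets of $\wt S_j$. Hence its complexity is $O(\La^{3/2})$.

The actions of $F^0$ are analytic and non-constant. So at each point each of them has a nonzero directional derivative of some positive order. The same derivative of $S_j^\omega$ is bounded away from zero near this point. For a function of one variable with $|f^{(d)}|\geq c>0$, the set $\{|f-y|<\eta\}$ has length $O(\eta^{1/d})$. By compactness, $\mes\{|S_j^\omega-y|<\eta\}\leq C\eta^c$ for all $y$ and $\eta$, with some constants $c,C>0$. Consequently
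$$\operatorname{dist}\big(\La S_j^\omega(x),\,\pi+2\pi\zz\big)\geq\exp(-\La^{1/3})$$
outside a set of measure $O(\La\exp(-c\La^{1/3}))$. For such $x$, Lemma \ref{wkb} shows that the entries of $M_j(x)$ have the same sign and the size required in (ii). Thus $h_{j,x}([0,\pi])$ lies in a translate of $(0,\pi)$ by an integer multiple of $2\pi$. This integer is $\nu_j(x)$, by statement 2) and the closeness of $\wt S_j$ to $S_j^\omega$.
\end{proof}

\subsection{Absence of Shapiro steps: proof of Theorem \ref{general}}

Let $S$ be a real-analytic function on $\TT^m$. At a point where $\partial_2S\neq0$, write its level curve in the $(x_1,x_2)$-torus as $x_2=g(x_1)$, and set $\mathcal J_S(x)=(g',g'')$. Let $\mathfrak m_S$ be the image under $\mathcal J_S$ of the signed measure $\partial_2S\,dx$. It is a finite signed measure on $\rr^2$. Differentiating the identity $S(x_1,g(x_1),\dots)=\operatorname{const}$ twice, we get
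$$\frac{g''}{1+g'^2}\,\partial_2S=-\Hess S(e,e).$$
Thus the function $z/(1+y^2)$ on $\rr^2$ is $\mathfrak m_S$-integrable, with integral $\mathcal K(S)$.

From now on $S_j$ denote the actions of $F^0$. By assumption, the measure $\mathfrak m=\sum_j\mathfrak m_{S_j}$ is nonzero. Bounded Lipschitz functions separate finite measures. Hence we can choose the function $\psi$ in (\ref{defH}) so that $\int\psi\,d\mathfrak m\neq0$.

\begin{lemma}\label{limit} As $(F,\omega)\to(F^0,0)$, one has $\omega H(\nu_j)\to\int\psi\,d\mathfrak m_{S_j}$.
\end{lemma}

\begin{proof} One has $\wt S_j\to S_j$ in $C^2$. Fix $\hat x$, and consider on the $x_2$-circle the signed measure with masses $\omega[\nu_j]$ at the jumps. By (\ref{nuj}), its value on an arc is $\frac1{2\pi}$ times the increment of $\wt S_j$ along the arc, up to $O(\omega)$. The function $\wt S_j$ has $O(\sqrt\La)$ intervals of monotonicity. So the total variation of the measure on an arc is at most $\frac1{2\pi}$ times that of $\wt S_j$, plus $O(\sqrt\omega)$.

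The finitely many arcs where $|\partial_2S_j|\leq\eta$ therefore contribute at most $\eta+o(1)$ to $\omega$ times the sum in (\ref{defH}). On the other arcs $\psi\circ\mathcal J_{\wt S_j}$ converges uniformly to the continuous function $\psi\circ\mathcal J_{S_j}$. Letting $\eta\to0$, we see that $\omega$ times the sum tends to the average over $x_2$ of $\psi(\mathcal J_{S_j})\,\partial_2S_j$. It is uniformly bounded, and we may integrate in $\hat x$.
\end{proof}

\begin{proof} {\bf of Theorem \ref{general}.} By Lemma \ref{limit}, there exist a ball $\mathcal U$ and $c_1>0$ such that $|H(\nu)|\geq4c_1\La$ for all $F\in\mathcal U$ and all small $\omega$. Proposition \ref{condii} and (\ref{sens}) give
\begin{equation}\liminf_{N\to\infty}\frac1N\,\EE\,|\partial_2h_x^N(\theta)|\geq c_1\La.\label{sensj}\end{equation}

Consider the drives $F+b$. By the variational equation, $\partial_bh_x^N$ is the integral over $\tau$ of a positive weight, and $\partial_2h_x^N$ is the integral of $\partial_2F_x(\tau)$ against the same weight. Hence
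\begin{equation}|\partial_2h_x^N|\leq C_2\,\partial_bh_x^N,\label{compare}\end{equation}
where $C_2$ is an upper bound for $|\partial_2F|$ on the torus, $F\in\mathcal U$. One has $V_\omega=\lim_N(2\pi\La N)^{-1}\EE\,h_x^N(\theta)$. Integrate (\ref{compare}) in $b$, and apply the Fatou lemma and (\ref{sensj}). We get
$$V_\omega(F+b)-V_\omega(F)\geq\frac{c_1}{2\pi C_2}\,b.$$
This proves statement 1).

One period lasts $2\pi\La$ units of the time $t$, and $\overline\Theta=\pi\int\sqrt{\max(1-F^2,0)}$. So (\ref{lyap}) gives the stated limit of $\gamma_\omega(F)$. In particular, $\gamma_\omega>0$ on $\mathcal U$ for small $\omega$.

Suppose that the attractor coincides almost everywhere with a continuous graph over a nonempty open set. By invariance and minimality of the linear flow on $\TT^{m+1}$, it does so over the whole torus. The continuous graph is invariant, and the exponent of the variational equation along it is $-\gamma_\omega(F)<0$. By unique ergodicity, the convergence to this exponent is uniform. Hence the flow map for some time $t>0$ sends a thin closed tube around the graph into its own interior. This remains true for the drive $F+b$ with small $b>0$. A solution for the latter drive then stays, as a real-valued function, at bounded distance from a solution for $F$. Thus $V_\omega(F+b)=V_\omega(F)$, which contradicts statement 1). Statement 2) is proved.
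\end{proof}

\subsection{Weak tones: proof of Theorem \ref{main}}

Set $f=B+A\cos\tau$. If $|1-B|<A$, then $\{f>1\}\cap(-\pi,\pi)$ is an interval centered at zero. For an entire function $G(\tau)$ consider the integral over this interval
$$W_G(B)=\int\frac f{\sqrt{f^2-1}}\,G(\tau)\,d\tau;$$
we omit the dependence on $A$. Denote by $W_1$, $W_2$, $W_{12}$ these integrals for
$$G=\cos\alpha_1\tau,\qquad G=\cos\alpha_2\tau,\qquad G=\cos\alpha_1\tau\cos\alpha_2\tau$$
respectively, and set $U=\partial_BW_{12}$.

\begin{lemma}\label{nonzero} The functions $W_1$, $W_2$, $U$ extend analytically to the domain $\{A>0,\ |B|<A+1\}$. For each $A>0$, none of the functions $W_1(B)$, $W_2(B)$, $U(B)$, $U(B)\pm U(-B)$ vanishes identically.
\end{lemma}

\begin{proof} For even $G$ the function $\widehat G(y)=G(\arccos y)$ is analytic on $(-1,\infty)$. Set $y_0=(1-B)/A$ and substitute $\cos\tau=y=y_0+(1-y_0)\sin^2\vartheta$. This gives
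$$W_G=\frac4{\sqrt A}\int_0^{\pi/2}\frac{f\,\widehat G(y)\,d\vartheta}{\sqrt{(1+f)(1+y)}},\qquad f=1+(A+B-1)\sin^2\vartheta.$$
Both factors under the root are positive for $|B|<A+1$, which yields the extension. At $B=1-A$ one has $W_1=W_2=\pi/\sqrt A\neq0$.

Let $\eta\to+0$. For $B=A+1-\eta$ the integral diverges at $\vartheta=0$, where $f\to1$ and $1+y\sim\eta/A+2\vartheta^2$. For $B=-A-1+\eta$ it diverges at $\vartheta=\frac\pi2$, where $y\to1$ and $1+f\sim\eta+2\cos^2\vartheta$. Thus
$$W_{12}(A+1-\eta)\sim\frac{\cos\pi\alpha_1\cos\pi\alpha_2}{\sqrt A}\log\frac1\eta,\qquad W_{12}(-A-1+\eta)\sim-\frac1{\sqrt A}\log\frac1\eta.$$
The numbers $\alpha_i$ are irrational, so $0<|\cos\pi\alpha_1\cos\pi\alpha_2|<1$. Hence the functions $W_{12}(B)$ and $W_{12}(B)\mp W_{12}(-B)$ are unbounded, and their derivatives do not vanish identically.
\end{proof}

We define $\mathcal E\subset\mathcal D$ by the equation
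\begin{equation}\big(U(B)^2-U(-B)^2\big)\prod_\pm(A-1\pm B)\,W_1(\pm B)\,W_2(\pm B)\,U(\pm B)=0.\label{exc}\end{equation}
By Lemma \ref{nonzero}, the left-hand side is analytic on $\mathcal D$ and vanishes on no horizontal segment.

\medskip

\begin{proof} {\bf of Theorem \ref{main}.} Let $(B,A)\in K$. The function $f$ crosses the level $1$ if $|1-B|<A$, and the level $-1$ if $|1+B|<A$. At least one of these cases holds, and $f$ is tangent to neither level. So for small $\delta$ the drive
$$F_x=f+\delta G_x,\qquad G_x(\tau)=\sum_ia_i\cos(x_i+\alpha_i\tau),$$
is transversal, with one or two actions.

Let $S_+$ be the action at the level $1$, if it exists. Differentiation of the contour integral for $S_+$ in $\delta$ gives
$$S_+=\operatorname{const}+\delta\sum_ia_iW_{\cos\alpha_i\tau}\cos x_i+\frac{\delta^2}2\,\partial_BW_{G_x^2}+O(\delta^3)$$
in the $C^2$-norm, uniformly on $K$. One has $a_1a_2W_1W_2\neq0$. So on each $(x_1,x_2)$-torus $S_+$ is a Morse function with four critical points, which are $O(\delta)$-close to the points of $\{0,\pi\}^2$. Its critical values differ from its values at the latter points by $O(\delta^3)$. Up to a common sign, the factors $(-1)^{\ind}$ equal the values of $\cos x_1\cos x_2$ at these points. One has
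$$\sum_{x_1,x_2\in\{0,\pi\}}\cos x_1\cos x_2\ G_x^2(\tau)=8a_1a_2\cos\alpha_1\tau\cos\alpha_2\tau,$$
and the same alternating sum annihilates the terms of $S_+$ of order zero and one. By (\ref{euler}),
$$\mathcal K(S_+)=\pm\frac2\pi\,a_1a_2\,U(B)\,\delta^2+O(\delta^3).$$

The shift of $\tau$ by $\pi$, together with a suitable translation of $x$, transforms $F_x$ into minus the drive with the parameter $-B$. Hence the action $S_-$ at the level $-1$, if it exists, is also non-constant, and
$$\mathcal K(S_-)=\pm\frac2\pi\,a_1a_2\,U(-B)\,\delta^2+O(\delta^3).$$
The set $K$ is compact and disjoint from (\ref{exc}). So, whatever the signs, the sum of $\mathcal K$ over the existing actions is nonzero on $K$ for all small $\delta>0$. Fix such a $\delta$. Theorem \ref{general} applies at each point of $K$, and finitely many of its balls cover the corresponding family of drives. This proves Theorem \ref{main}.
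\end{proof}

\subsection{Schr\"odinger operators: proof of Theorem \ref{thschr}}

For a regular value $E$ of $v$, orient the curve $\Gamma_E=\{v=E\}$ as the boundary of $\{v<E\}$. Let $\varkappa$ be its signed curvature, and set $I_r(E)=\int_{\Gamma_E}\varkappa^r\,ds$. Let $\mathcal E_v$ consist of the critical values of $v$ and of those regular values in its range at which $I_r=0$ for all odd $r\geq3$.

\begin{lemma}\label{finite} The set $\mathcal E_v$ is finite.
\end{lemma}

\begin{proof} Let $E_1<E_2$ be consecutive critical values. Follow the components of $\Gamma_E$, $E\in(E_1,E_2)$, as $E$ increases, up to the first level $E_*\geq E_2$ at which one of them reaches a critical point. Such a point is a maximum or a saddle. Integration over these components extends each $I_r$ analytically to $(E_1,E_*)$.

Let $E\to E_*$, and magnify neighborhoods of these critical points by the factor $(E_*-E)^{-1/2}$. The curves converge to a nonempty finite collection $Q$ of ellipses, on which $\varkappa<0$, and branches of hyperbolas, on which $\varkappa>0$. At the distance $\varrho$ from a critical point the curvature is $O(1/\varrho)$, so for $r\geq3$ the distant parts are negligible. Therefore
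$$(E_*-E)^{(r-1)/2}I_r(E)\to\int_Q\varkappa^r\,ds.$$

Suppose that the limits vanish for all odd $r\geq3$. By the Weierstrass approximation theorem, $\int_Q\varkappa^3\varphi(\varkappa^2)\,ds=0$ for every continuous function $\varphi$. If $Q$ contains no hyperbola, this fails for $\varphi=1$. Otherwise it fails for a nonnegative bump function $\varphi$ concentrated near zero, since the curvature of the ellipses is bounded away from zero.

Thus some $I_r$ has no zeros near $E_*$, and by analyticity its zeros do not accumulate in $(E_1,E_2]$. The same argument for $-v$ shows that $\mathcal E_v$ does not accumulate at $E_1$ from the right.
\end{proof}

\begin{proof} {\bf of Theorem \ref{thschr}.} By compactness it suffices to treat a neighborhood of one point $E_0\in J$. Set $\La=\log\la$. After conjugation by the rotation through $\frac\pi4$, the transfer matrix of (\ref{schr}) at the energy $\la E$ is
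$$M(x)=\frac{\la(v(x)-E)}2\left(\begin{matrix}1&1\\1&1\end{matrix}\right)+\left(\begin{matrix}0&-1\\1&0\end{matrix}\right).$$
Take the lift $h_x$ that depends continuously on $E-v(x)$ and equals $\theta\mapsto\theta+\pi$ when $E=v(x)$. It is nondecreasing in $E-v(x)$. By the chain rule,
\begin{equation}|\partial_2h_x^N|\leq\max|\partial_2v|\cdot\partial_Eh_x^N.\label{compare2}\end{equation}
By the Sturm oscillation theorem, $\mathcal N_\la(\la E)=\lim_N(2\pi N)^{-1}\EE\,h_x^N(\theta)$.

Let $\wt v$ be the truncation of the Fourier series of $v$ at degree $\La$, and let $\nu$ be the characteristic function of $\{\wt v<E\}$. Conditions (i) and (ii) hold with $k=1$, $\Theta_1=1$, $\nu_1=\nu$ and the exceptional set $\{|v-E|<e^{-\sqrt\La}\}$. As $(E,\la)\to(E_0,\infty)$, the curves $\{\wt v=E\}$ converge to $\Gamma_{E_0}$ in $C^2$. Hence
\begin{equation}H(\nu)\to\frac1{2\pi}\int_{\Gamma_{E_0}}\psi(g',g'')\,dx_1.\label{hlim}\end{equation}

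For odd $r$ one has $\varkappa^r\,ds=(g'')^r(1+g'^2)^{(1-3r)/2}\,dx_1$ along the oriented curve, wherever it is not vertical. Some $I_r(E_0)$ with odd $r$ is nonzero. So the image under $(g',g'')$ of the signed measure $dx_1$ on $\Gamma_{E_0}$ is nonzero, and we can choose $\psi$ for which the limit (\ref{hlim}) is nonzero. By (\ref{sens}) and (\ref{compare2}), $\liminf_NN^{-1}\EE\,\partial_Eh_x^N$ is then bounded from below by a positive constant, for all $E$ near $E_0$ and all large $\la$. Integration in $E$ and the Fatou lemma complete the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{abd} Avila, A.; Bochi, J.; Damanik, D. {\it Cantor spectrum for Schr\"odinger operators with potentials arising from generalized skew-shifts,} Duke Math. J., \textbf{146} (2009), 253--280.

\bibitem{bibgl} Bibilo, Yu.; Glutsyuk, A.A. {\it On families of constrictions in model of overdamped Josephson junction and Painlev\'e 3 equation,} Nonlinearity, \textbf{35} (2022), 5427--5480.

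\bibitem{bjerklov} Bjerkl\"ov, K. {\it Positive Lyapunov exponent and minimality for the continuous 1-d quasi-periodic Schr\"odinger equation with two basic frequencies,} Ann. Henri Poincar\'e, \textbf{8} (2007), 687--730.

\bibitem{boa} Bondeson, A.; Ott, E.; Antonsen, T.M. {\it Quasiperiodically forced damped pendula and Schr\"odinger equations with quasiperiodic potentials: implications of their equivalence,} Phys. Rev. Lett., \textbf{55} (1985), 2103--2106.

\bibitem{bourgain} Bourgain, J. {\it Green's function estimates for lattice Schr\"odinger operators and applications,} Annals of Mathematics Studies, \textbf{158}. Princeton University Press, 2005.

\bibitem{bg} Buchstaber, V.M.; Glutsyuk, A.A. {\it On determinants of modified Bessel functions and entire solutions of double confluent Heun equations,} Nonlinearity, \textbf{29} (2016), 3857--3870.

\bibitem{bkt} Buchstaber, V.M.; Karpov, O.V.; Tertychnyi, S.I. {\it The rotation number quantization effect,} Theoret. and Math. Phys., \textbf{162} (2010), 211--221.

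\bibitem{cs} Chulaevsky, V.A.; Sinai, Ya.G. {\it Anderson localization for the 1-D discrete Schr\"odinger operator with two-frequency potential,} Comm. Math. Phys., \textbf{125} (1989), 91--112.

\bibitem{dk} Duarte, P.; Klein, S. {\it Lyapunov exponents of linear cocycles. Continuity via large deviations,} Atlantis Press, 2016.

\bibitem{fedoryuk} Fedoryuk, M.V. {\it Asymptotic analysis. Linear ordinary differential equations,} Springer, 1993.

\bibitem{g26} Glutsyuk, A.A. {\it On phase-lock area parquet in a special slow-fast limit of model of Josephson junction.} Preprint https://arxiv.org/abs/2607.26158

\bibitem{gs01} Goldstein, M.; Schlag, W. {\it H\"older continuity of the integrated density of states for quasi-periodic Schr\"odinger equations and averages of shifts of subharmonic functions,} Ann. of Math., \textbf{154} (2001), 155--203.

\bibitem{gs11} Goldstein, M.; Schlag, W. {\it On resonances and the formation of gaps in the spectrum of quasi-periodic Schr\"odinger equations,} Ann. of Math., \textbf{173} (2011), 337--475.

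\bibitem{gsv} Goldstein, M.; Schlag, W.; Voda, M. {\it On the spectrum of multi-frequency quasiperiodic Schr\"odinger operators with large coupling,} Invent. Math., \textbf{217} (2019), 603--701.

\bibitem{gopy} Grebogi, C.; Ott, E.; Pelikan, S.; Yorke, J.A. {\it Strange attractors that are not chaotic,} Physica D, \textbf{13} (1984), 261--268.

\bibitem{gl} Grepstad, S.; Lev, N. {\it Sets of bounded discrepancy for multi-dimensional irrational rotation,} Geom. Funct. Anal., \textbf{25} (2015), 87--133.

\bibitem{hg} Hadwiger, H.; Glur, P. {\it Zerlegungsgleichheit ebener Polygone,} Elem. Math., \textbf{6} (1951), 97--106.

\bibitem{herman} Herman, M.R. {\it Une m\'ethode pour minorer les exposants de Lyapounov et quelques exemples montrant le caract\`ere local d'un th\'eor\`eme d'Arnold et de Moser sur le tore de dimension 2,} Comment. Math. Helv., \textbf{58} (1983), 453--502.

\bibitem{huntott} Hunt, B.R.; Ott, E. {\it Fractal properties of robust strange nonchaotic attractors,} Phys. Rev. Lett., \textbf{87} (2001), 254101.

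\bibitem{jaeger} J\"ager, T. {\it Strange non-chaotic attractors in quasiperiodically forced circle maps,} Comm. Math. Phys., \textbf{289} (2009), 253--289.

\bibitem{jm} Johnson, R.; Moser, J. {\it The rotation number for almost periodic potentials,} Comm. Math. Phys., \textbf{84} (1982), 403--438.

\bibitem{krs} Kleptsyn, V.A.; Romaskevich, O.L.; Schurov, I.V. {\it Josephson effect and slow-fast systems} (in Russian), Nanostructures. Mathematical Physics and Modelling, \textbf{8} (2013), 31--46.

\bibitem{milnor} Milnor, J. {\it On the Betti numbers of real varieties,} Proc. Amer. Math. Soc., \textbf{15} (1964), 275--280.

\bibitem{rboag} Romeiras, F.J.; Bondeson, A.; Ott, E.; Antonsen, T.M.; Grebogi, C. {\it Quasiperiodically forced dynamical systems with strange nonchaotic attractors,} Physica D, \textbf{26} (1987), 277--294.

\bibitem{young} Young, L.-S. {\it Lyapunov exponents for some quasi-periodic cocycles,} Ergodic Theory Dynam. Systems, \textbf{17} (1997), 483--504.

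\end{thebibliography}
\end{document}
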